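# A twelfth-power bound for the Graph Minor Structure Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a non-planar graph on $t$ vertices. By the Graph Minor Structure Theorem, $H$-minor-free graphs are clique-sums of graphs that embed, up to few apex vertices and few shallow vortices, in surfaces where $H$ does not embed. Gorsky, Seweryn, and Wiederrecht bounded the number of apices and the depth of the vortices by $O(t^{2300})$. We show that $t^{12+o(1)}$ apices and $O(t^2)$ vortices of depth $O(t^8\sqrt{\log t})$ suffice. The proof does not use any earlier version of the structure theorem. It includes a grid theorem for minor-free graphs and a new bound on the representativity that forces a given minor.

## 1 Introduction

The Graph Minor Structure Theorem (GMST) of Robertson and Seymour [RS03] describes the graphs that exclude a fixed minor. Many of its applications inherit its constants, so one would like to know their true order.

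A graph $G$ is *$(a,b,d)$-near embeddable* in a closed surface $\Sigma$ if, after deleting at most $a$ *apices*, it is the union of a graph $G_0$ embedded in $\Sigma$ and at most $b$ disjoint *vortices*. Each vortex has its own disc, and the interiors of these discs avoid $G_0$ and each other. It also has points $p_1,\dots,p_n$ in order around its disc and a path decomposition $X_1,\dots,X_n$ with bags of size at most $d$. Every vertex it shares with $G_0$ is some $p_i$ and lies in $X_i$.

**Our result.**

**Theorem 1.1.** For every non-planar graph $H$ on $t$ vertices, every $H$-minor-free graph can be obtained by clique-sums from graphs that are $\big(t^{12+o(1)},\,O(t^2),\,O(t^8\sqrt{\log t})\big)$-near embeddable in surfaces where $H$ does not embed.

**A short history of the bounds.** The first explicit bound, $2^{\mathrm{poly}(t)}$, is due to Kawarabayashi, Thomas, and Wollan [KTW21]. Gorsky, Seweryn, and Wiederrecht (GSW) [GSW25] obtained $O(t^{2300})$, and we know of no better bound in the literature. Their exponent is the product of $115$, from their Local Structure Theorem, and $20$, from a grid theorem. The second factor can be lowered: the exponent $9$ of Chuzhoy and Tan [CT21] in the Grid Theorem has recently been reduced to $6$ by Hajiaghayi [Haj26]. No such substitution gets below $115$.

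Unlike GSW, we do not discuss algorithms or optimise the constant in the number of vortices.

### 1.1 The Local Structure Theorem

The *torso* of $G$ at $V_0\subseteq V(G)$ arises from $G[V_0]$ by making the neighbourhood of each component of $G-V_0$ a clique. For minor-free graphs, our local theorem replaces the exponent $115$ by $8$.

**Theorem 1.2.** There is $a=O(t^8\log^{3/2}t)$ such that every $K_t$-minor-free graph $G$ with a model of the $(5a\times 5a)$-grid has a set $V_0\subseteq V(G)$ with the following properties.

1. The torso at $V_0$ is $(a,O(t^2),O(t^8\sqrt{\log t}))$-near embeddable in a surface of Euler genus $O(t^2)$, and every triangle-free minor of the embedded part is a minor of $G$.
2. Every component of $G-V_0$ has at most $a$ neighbours and contains no column of the grid model.

Two further results lead from here to Theorem 1.1.

**Theorem 1.3.** A $K_t$-minor-free graph without a $(k\times k)$-grid minor has treewidth at most $t^4k\cdot(tk)^{o(1)}$.

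**Theorem 1.4.** There is a constant $c$ such that, if $H$ embeds in a surface $\Sigma$ of Euler genus $g\ge1$, then every graph embedded in $\Sigma$ with representativity at least $cg^4(|V(H)|+|E(H)|)$ has an $H$-minor.

Treewidth bounds linear in $k$ are known [DH08, GSTW25], as is a polynomial bound on the representativity [GSW25]. These were deduced from the structure theorem and carry its constants.

### 1.2 A short overview of our proof

As in [KTW21, GSW25], we start from a flat wall and grow a surface with holes by gluing in flat strips. Each step uses up $O(t)$ of the cycles around each hole. Three ideas keep the bounds small.

- A bounded-degree *frame* records the non-planarity at the holes and limits the process to $O(t^2)$ steps. It is inspired by Bruhn, Heinlein, and Joos [BHJ18].
- Transactions are orthogonalised by averaging over many cycles. This builds on the cozy nests and gangplanks of GSW, and on their observation that a cycle dragged through a flat region forces a large transaction.
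- The sparsity of minor-free graphs replaces a large-scale use of the Erdős–Szekeres theorem.

### 1.3 The structure of this paper

Section 2 fixes notation. Sections 3 to 5 develop the tools for Theorem 1.2, which is proven in Section 6. Sections 7 and 8 prove Theorems 1.3 and 1.4, and Section 9 derives Theorem 1.1.

## 2 Preliminaries

Throughout, $t\ge5$ and $\lambda:=2t$. A *linkage* is a set of disjoint paths.

**Reductions.** Let $U$ be a connected vertex set with at most three neighbours. To *reduce* $U$ is to delete it and make its neighbourhood a clique. A linkage with no end in $U$ survives by omitting the vertices of $U$, and we keep its name.

**Observation 2.1.** Reductions create no new triangle-free minors.

*Proof.* Consider a model in the reduced graph. If $N(U)$ meets three branch sets, then two of them need not be adjacent, and we add $U$ to the third. Otherwise add $U$ to a branch set containing the most vertices of $N(U)$, if there is one. ∎

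**Societies.** A *society* $(G,\Omega)$ is a graph with a cyclically ordered vertex set $\Omega$. A *transaction* is a linkage between two disjoint segments of $\Omega$. It is *crooked* if no path has its two ends consecutive among all the ends. A *cross* is a pair of disjoint paths whose ends alternate in $\Omega$.

A *rendition* is a drawing of $G$, with crossings, in a disc with $\Omega$ on the boundary in order, together with closed discs called *cells*. Every edge lies in a cell. Cells have disjoint interiors, and their boundaries meet the drawing and each other only in vertices, their *nodes*. Every cell has at most three nodes, except possibly one, the *vortex*. A society with a vortex-free rendition is *flat*.

A *flap* is a component of the graph induced by the interior vertices of a non-vortex cell. After reducing all flaps, everything outside the vortex can be drawn without crossings. The *depth* of the vortex is the largest order of a transaction in the society formed by its contents and nodes.

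**Proposition 2.2 (Two Paths Theorem, see [RS90]).** A society is flat if and only if it has no cross.

**Proposition 2.3 ([RS90]; [KTW21, Lemma 3.6]).** For $p\ge4$, every society has a crooked transaction of order at least $p$ or a rendition whose vortex has depth at most $6p$. A vortex of depth $d$ has a path decomposition whose $i$th bag contains the $i$th node and whose consecutive bags share at most $d$ vertices.

**Collars.** A *collar* is a graph embedded in an annulus whose two boundary curves are cycles of the graph. A *nest* in it is a sequence of disjoint cycles $C_1,\dots,C_s$ going around the annulus, listed outwards, with $C_s$ the outer boundary. Following GSW, it is *cozy* if for $j<s$ no $C_j$-path lies outside $C_j$ and avoids $C_{j+1}$. Any nest becomes cozy by pushing $C_{s-1},\dots,C_1$ outwards in turn.

A *column* runs from $C_s$ to $C_1$ and meets each $C_j$ in one subpath. An *arch of height $j$* climbs from $C_1$ to $C_j$ in the same manner, follows $C_j$, and descends to $C_1$. With an arc of $C_1$ it bounds a disc, whose intersection with $C_i$ is the $i$th *plank* of the arch. The discs of disjoint arches are disjoint or nested, and nested arches have distinct heights.

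A *graph with collars* contains disjoint collars to which the rest of the graph attaches only at the inner boundaries. A linkage $\mathcal Q$ in it is *taut* if the union of $\mathcal Q$ and the nests contains no linkage with the same pairs of ends and fewer edges off the nests.

**Lemma 2.4.** Suppose the nests are cozy and $\mathcal Q$ is taut with all ends on boundaries of collars. Suppose no path has its two ends consecutive among the ends on an outer boundary. Then between $C_1$ and $C_s$ the linkage consists of columns, arches, and subpaths of $C_1$.

*Proof.* Call a subpath in this annulus a *valley* if its ends lie on some $C_j$ and the rest of it lies strictly inside $C_j$. By coziness it suffices to exclude valleys.

A valley and an arc of $C_j$ bound a disc. Choose $j$ maximal and then the disc minimal, so that $\mathcal Q$ avoids its interior. If $\mathcal Q$ met the boundary of the disc in a single subpath, we could replace that subpath by the rest of the boundary, contrary to tautness. So another subpath lies within the arc. If $j=s$, it is a whole path with consecutive ends. If $j<s$, it continues outwards at both ends and reaches $C_{j+1}$ by coziness. This gives a valley at $C_{j+1}$. ∎

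## 3 Orthogonalising transactions

Consider a graph with collars, each with a cozy nest of $s$ cycles, and let $4\le k<s$. A linkage is *low* if every path begins and ends with a column of a nest $C_k,\dots,C_s$ and otherwise never goes beyond $C_{k+1}$ in any collar.

**Lemma 3.1.** There is a constant $c$ such that the following holds for $p\ge k$. Let $\mathcal Q$ be a linkage with all ends on outer boundaries. In each case below, the new linkage lies in the union of $\mathcal Q$ and the nests.

1. If $\mathcal Q$ consists of at least $cps/k$ paths between two disjoint classes of collars, there is a low linkage of order $p$ between these classes.
2. If $\mathcal Q$ is a crooked transaction of order at least $cps/k$ on one outer boundary, there is a low crooked transaction of order at least $p$ on it.
3. If there is only one collar and $\mathcal Q$ is a cross, there is a low cross.

*Proof.* We may assume that $\mathcal Q$ is taut. In case 1, call every collar *active*. Otherwise call a collar active if at least two paths meet its $C_{k+1}$. By tautness, $\mathcal Q$ does not go beyond $C_{k+1}$ in an inactive collar.

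A *cap* is the part of an arch outside $C_k$ in an active collar. Let $J$ consist of $\mathcal Q$ without its caps, together with $C_1,\dots,C_k$ of each active collar. Let $\Omega$ be the set of ends of $\mathcal Q$. These have degree one in $J$, and every linkage in $J$ between vertices of $\Omega$ is low.

Fix any set of capped arches. For $Q\in\mathcal Q$ and $2\le j\le k$, let $Q^j$ be the walk obtained by shortcutting these arches along their $j$th planks. A vertex lies on at most one path of $\mathcal Q$ and at most $s$ planks, hence on at most $2s$ walks. Therefore:

$(*)$ A set meeting all the walks of $q$ paths has at least $q(k-1)/(2s)$ vertices.

Case 1 follows from Menger's theorem by shortcutting all capped arches.

In the other cases let $h$ be the collar containing $\Omega$, and suppose the conclusion fails. Then $(J,\Omega)$ has a rendition, with a vortex of depth at most $6p$ in case 2 and without a vortex in case 3. Call the subpaths of $\mathcal Q$ between consecutive cycles *legs*. By suppressing vertices beforehand, assume that legs, and the parts of columns outside $C_k$, are single edges. In this proof, "the cycles" are $C_1,\dots,C_k$ of the active collars.

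**Claim 3.1.1.** Each of the cycles is joined to $\Omega$ by four disjoint paths in $J$.

*Proof.* This is clear in $h$. Let $C$ be a cycle of another collar $g$, and let $S$ be a minimal $\Omega$–$C$ separator with $|S|\le3$.

Suppose some $v\in S$ lies on $C_k$ of an active collar $g'\ne g$. Take an $\Omega$–$C$ path meeting $S$ only in $v$, and a lower cycle $C'$ of $g'$ avoiding $S$. The path meets $C'$ after $v$. If $g'\neq h$, it also meets $C'$ before $v$. If $g'=h$, some column joins $\Omega$ to $C'$ and avoids $S$. Either way $S$ does not separate.

Now the two paths of $\mathcal Q$ reaching $C_{k+1}$ in $g$ contain four disjoint $\Omega$–$C$ paths, one of which avoids $S$. Replacing its caps by their $k$th planks gives an $\Omega$–$C$ walk in $J-S$, a contradiction. ∎

Hence a flap meeting one of the cycles has two neighbours on it, and no flap meets two of them. Reduce the flaps that avoid all cycles $C_2,\dots,C_k$. At $C_2$ this only creates legs to $C_1$, and the legs remain in order along both cycles. The remaining flaps are subpaths of cycles. So each non-vortex cell contains only subpaths of one cycle and possibly one further node with its edges, or just edges between nodes. We draw these without crossings.

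A *segment* is either the cycle $C_k$ of an active collar other than $h$, or the path between two consecutive vertices of $\Omega$ along $C_k$ in $h$. It is *bad* if it contains a vertex of the vortex, and *good* otherwise. Deleting a segment leaves a connected graph, so a good segment borders an empty disc. We draw its caps there, and call the resulting graph $K$.

An arch is *bad* if its cap stands on a bad segment. Let $N$ be the set of vertices of the vortex, of the bad segments, and of the planks $2,\dots,k$ of bad arches. Curves are required to meet $K$ only in vertices, and their *length* is the number of these vertices.

**Claim 3.1.2.** Let $R$ be a subpath of some $C_j$, $j\ge2$, with no edge or inner vertex in the vortex. Suppose all other edges at its inner vertices are legs to one cycle $C'$. Then any two vertices of $R$ are joined by a curve of length $O(p)$.

*Proof.* Extend $R$ along $C_j$ in both directions until it reaches the vortex or closes up. The resulting curve has two sides, and $C'$ can change sides only through the vortex. By Menger's theorem, at most $6p$ vertices cut $C'$ into pieces that do not change sides.

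The legs from $R$ arrive on $C'$ in order. So $R$ splits into $O(p)$ subpaths, each with all its legs on one side. A curve can follow each subpath on the other side. ∎

**Claim 3.1.3.** Every vertex of $N$ outside the vortex is joined to the vortex by a curve of length $O(p)$.

*Proof.* For bad segments use Claim 3.1.2. Now consider a *brick* under a bad arch, that is, a cycle formed by two consecutive legs and arcs of $C_j$ and $C_{j+1}$, where $2\le j<k$.

If the brick meets the vortex, Claim 3.1.2 applied to subpaths of its two arcs gives the required curves for all its vertices. Otherwise it bounds a face. Indeed, it is induced, and deleting it leaves $K$ connected, since $\mathcal Q$ climbs from $C_1$ to $C_k$ at least four times and at most two of these ascents meet the brick.

From a plank we therefore climb through fewer than $k\le p$ faces until we reach a bad segment or a brick meeting the vortex. ∎

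Every path of $\mathcal Q$ meets $N$. Otherwise it is drawn as an arc, and the vortex and $N$, which together form a connected set, lie on one side. The paths with an end on the other side stay there and do not cross. Among these and the arc itself, an innermost one has consecutive ends, a contradiction. This settles case 3, where $N=\emptyset$.

In case 2, take the two extreme paths at one end segment of $\mathcal Q$ and follow each until it first meets $N$. Continue to the vortex by Claim 3.1.3. The union of these routes and the vortex contains an arc between the two starting vertices that crosses the vortex at most once. Let $S$ consist of the vertices on the two short curves and of at most $6p$ vertices separating the two sides of the arc within the vortex.

Shortcut the bad arches. The walks of the other $|\mathcal Q|-2$ paths lie in $K$ and pass from one side of the arc to the other. Their new vertices lie in $N$, so they can do this only through $S$. As $|S|=O(p)$, $(*)$ gives $|\mathcal Q|=O(ps/k)$, a contradiction for large $c$. ∎

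## 4 Forcing a model of $K_{t,t}$

A *site* is a collar with a nest of at least $3\lambda$ cycles, the first being its inner boundary, and with $2\lambda$ disjoint *spokes* joining its two boundaries. The outer ends of the spokes are $x_\lambda,\dots,x_1,y_1,\dots,y_\lambda$ in cyclic order.

A *tour* consists of a sequence of disjoint sites and $\lambda$ *lanes*. Lane $j$ comprises a path to $x_j$ of the first site, a path from $y_j$ of each site to $x_j$ of the next, and a path from $y_j$ of the last. All these paths are disjoint and meet the sites only in the named ends.

A *cross at a site* is a cross on its outer boundary that enters and leaves the site only through the inner boundary and avoids the rest of the tour. The next lemma is a variant of the usual arguments with crosses and jumps [Chu15, KTW21, GSW25].

**Lemma 4.1.** Consider a tour in a $K_{t,t}$-minor-free graph.

1. Fewer than $4t^2$ sites can have pairwise disjoint crosses.
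2. Let $U$ be a subgraph of maximum degree at most $8$ that avoids lanes $2,\dots,\lambda$ and meets the sites only in inner boundaries. Suppose $U$ contains $m$ inner boundaries, each joined in $U$ to another one or to lane $1$. Then $m<24t^2$.

*Proof.* In each site make $C_2,\dots,C_s$ cozy. By Lemma 2.4 we may assume that the spokes cross these cycles as columns.

Fix $i$. Route each lane $j<i$ from $x_j$ to $y_j$ along the $j$th cycle from the outside, on the side of $x_1,y_1$. Route each lane $j>i$ along the $(\lambda+1-j)$th cycle from the outside, on the opposite side. These routes are disjoint and leave both spokes of lane $i$ free. We can leave lanes $i$ and $i+1$ free in the same way.

(1) At a site with a cross, free lanes $i$ and $i+1$. An arc of the next cycle makes them adjacent. Make the cross low using Lemma 3.1 with $k=4$. By Menger's theorem, four further cycles let us link the four free spokes to the four columns of the cross. This preserves the cyclic order, so the two lanes are exchanged. With $\binom\lambda2$ crosses we reverse the order of the lanes, exchanging every pair once. This gives a $K_\lambda$-minor, and $K_\lambda\supseteq K_{t,t}$.

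(2) A free lane can occupy $C_2$. It then touches the inner end of the spoke at $x_1$, which we call the *mark* of the site. In each relevant component of $U$ that misses lane $1$, connect lane $1$ to one inner boundary in this way.

At least $m/2$ of the $m$ sites remain. In these we will free a lane $i>1$, and the route of lane $1$ does not depend on $i$. So $U$ and lane $1$ contain a tree of maximum degree at most $12$ with $m/2$ marks. If $m\ge24t^2$, we can cut off $t$ disjoint subtrees with between $t$ and $12t$ marks each. Let lanes $2,\dots,t+1$ touch each subtree at different marks. This gives a $K_{t,t}$-minor. ∎

**Lemma 4.2 (Opening a site).** Consider a site of a tour, a nest of more than $5\lambda$ cycles in it, and disjoint columns for this nest. Choose disjoint arcs of the outer boundary. In the first choose $4\lambda$ *reserved* columns, and in each of the others, if any, a *block* of $2\lambda$ columns.

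Then the site can be dropped and the lanes continued within its outer $5\lambda$ cycles so that they visit the blocks in turn. Each lane leaves along one column of the block and returns along another, in the cyclic order required of spokes. Every column outside the chosen arcs, followed outwards, meets lane $1$ before any other lane.

*Proof.* Within the outer $2\lambda$ cycles, link the ends of the spokes to the first $2\lambda$ reserved columns. This is possible because fewer than $2\lambda$ vertices miss a spoke, a column, and a cycle. The cyclic order is preserved.

Split this bundle between $y_\lambda$ and $x_\lambda$. Using the next $2\lambda$ cycles, one per path, send the two parts around in opposite directions to the other reserved columns. They arrive in the linear order $x_\lambda,\dots,x_1,y_1,\dots,y_\lambda$.

Among the last $\lambda$ cycles, lane $j$ takes the $j$th from the inside and goes the long way round from $x_j$ to $y_j$. At each block it descends along the $j$th column and resumes from the $j$th last. ∎

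Sites whose spokes continue the blocks can thus be inserted into the tour.

## 5 Flattening transactions

Put $n_0:=72t^2$, $s_0:=14\lambda(n_0+2)=O(t^3)$, and $r:=6\lambda$.

**Definition 5.1.** A *chart of depth $s$* writes a $K_{t,t}$-minor-free graph as $\Gamma\cup B$, where $\Gamma$ is embedded in a connected surface with holes. Each hole is bounded by a cycle of $\Gamma$, its *rim*, and $\Gamma\cap B$ is the union of the rims. The part of $\Gamma$ in some annulus around each hole is a site with $s$ cycles, the *collar* of the hole. The collars, and possibly further sites, belong to a tour in $\Gamma$. We refer to the $j$th cycle of a collar as *level $j$*, so the rim is level $1$.

Let $\mathcal P$ be a linkage in which each path consists of a *first* column, a *middle part* in $B$ internally disjoint from the rims, and a *last* column. Assume that at each hole the first columns are consecutive.

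A *strip* consists of *side paths* $L_r,\dots,L_1,R_1,\dots,R_r\in\mathcal P$. Their first columns occur in this order along a rim arc that contains no last column. Their last columns occur in this order, in either direction, along a rim arc that contains no first column. We use the following terms.

- The side paths with index at most $r/2$ are *inner*.
- $D_j$ is the cycle formed by $L_j$, $R_j$, and two arcs at level $j$.
- $I$ and $I'$ are the two rim arcs strictly between $L_1$ and $R_1$, with $I$ at the first columns.
- The *gap paths* are the paths of $\mathcal P$ whose first column meets $I$.
- The two *rectangles* are the parts of $\Gamma$ between $L_r$ and $R_r$, from level $1$ to level $r$.

Given a set $Z'$ avoiding $I$, the *core* $K$ is the component containing $I$ of the graph obtained from $B$ by deleting $Z'$ and the side paths. Let $T$ be the union of the rectangles, the middle parts of the side paths, and $K$ with its edges to the side paths.

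**Lemma 5.2.** There is $p=O(t^6\sqrt{\log t})$ with the following property. Suppose the chart has at most $n_0$ holes and depth between $26\lambda$ and $s_0$, and $|\mathcal P|\ge p$. Let $W$ be a set of at most $4n_0$ vertices, and $\Lambda$ a subgraph of maximum degree at most $12$ containing $\mathcal P$ and the rims. Then there are a set $Z'$ of $O(t^2)$ vertices and a strip such that:

1. There are at least $2s_0+8\lambda$ gap paths. Outside the rectangles and in disjoint arcs, the hole containing $I$ has $2\lambda$ *spare* first columns on each side of the strip and $4\lambda$ reserved columns.
2. $T$ avoids $Z'\cup W$, and no edge of $\Lambda$ joins $K$ to $Z'$.
3. All neighbours of $K$ in $B$ lie in $Z'$ or on inner side paths, and $K$ meets the rims only in the two arcs between $L_{r/2}$ and $R_{r/2}$.
4. The society $(T,V(D_r))$ is flat.

*Proof.* At each hole reserve $4\lambda$ consecutive columns, starting where the first columns begin, or all columns if there are fewer. Set their paths aside.

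**Boxes.** By [Kos84, Tho84], every minor of our graph has at most $\varepsilon=O(t\sqrt{\log t})$ times as many edges as vertices. Let $q:=7(2s_0+8\lambda+3r^2)$, $S:=\lceil8\varepsilon q\rceil$, and $N:=ct^2$ for a large constant $c$. Choose $p$ so that at least $NS$ paths remain, and take $NS$ of them.

Divide their first columns, and their last columns, into a total of at most $4N$ intervals of size at most $S$, each within one hole. Contracting the corresponding rim arcs shows that at most $4\varepsilon N$ pairs of intervals are joined by a path. So the pairs joined by at least $q$ paths carry half of all the paths. A maximal matching among these pairs has at least $N/4$ members, which we call *boxes*.

In each box split $q$ paths into seven equal groups by the order of their first columns. From each of groups $2$, $4$, and $6$ select $r^2$ paths so that the three selections have their last columns in disjoint intervals. To do so, scan the last columns and always serve the unserved group that first collects $r^2$ new paths.

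By the Erdős–Szekeres theorem each selection contains a monotone bundle of $r$ paths, and two of these bundles have the same direction. Call them $L_r,\dots,L_1$ and $R_1,\dots,R_r$. The odd groups provide the gap paths and spare columns for (1). Either we have a strip, or the last columns occur in the order $R_1,\dots,R_r,L_r,\dots,L_1$, and we call the box *twisted*.

We will apply Lemma 4.1 three times. Each time we temporarily open all collars with $4\lambda$ reserved columns and insert sites built in the boxes. The first columns of $2\lambda$ gap paths serve as the block and the spokes of such a site.

**Twisted boxes.** Join $L_j$ to $R_j$ at level $j$ at their first columns and at level $r+1-j$ at their last columns. These $r$ disjoint cycles and the spokes form a site. Its inner boundary is joined to lane $1$ by the rest of the last column of $L_1$. By Lemma 4.1(2) there are fewer than $24t^2$ twisted boxes. Discard them.

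**Isolation.** The *targets* of a strip are its non-inner side paths and all side paths of other strips. We grow a forest, initially empty, and begin with $Z'=\emptyset$. Suppose some unmarked strip has a path in $B-Z'$, possibly trivial, from its arc $I$ to the forest or a target, which otherwise avoids the forest and all side paths. Then add this path, put its ends in $Z'$, and mark the strip. Repeat while possible.

The forest is subcubic, and each component has one vertex on a side path, its *root*. In each component, at most one marked strip has the root on its own inner side paths, and it is not the strip that started the component. So at least half of the $m$ marked strips are not of this kind.

Select each marked strip with probability $1/2$. Retain a selected strip if its root is on no inner side path of a selected strip. Some outcome retains at least $m/8$ strips. For each of these insert the site formed by $D_1,\dots,D_{r/2}$ and the spokes. Let $U$ consist of their cycles $D_1$, their components of the forest, and the side paths from these roots to lane $1$. Lemma 4.1(2) gives $m<192t^2$, so $|Z'|=O(t^2)$.

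Discard the marked strips and those whose side paths or rectangles meet $Z'\cup W$. The remaining cores have no neighbours on their targets outside $Z'$, so they are pairwise disjoint. Discard also the strips whose core contains a vertex of $W$, a $\Lambda$-neighbour of $Z'$, or an entire rim. In total we have discarded $O(t^2)$ strips. The others satisfy (2). They satisfy (3) because every maximal rim arc in $K$ must now end next to inner side paths.

**Flatness.** The remaining graphs $T$ are disjoint. In each, the part between $D_{r/2+1}$ and $D_r$ is a site, and a cross in $(T,V(D_r))$ is a cross at this site. By Lemma 4.1(1) and Proposition 2.2, some strip satisfies (4) if $c$ is large. ∎

## 6 The local structure theorem

Let $G$ be as in Theorem 1.2. Since $K_{t,t}$ has a $K_t$-minor, every graph obtained from $G$ by deletions and reductions is $K_{t,t}$-minor-free.

### 6.1 Frames

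A *frame* of a chart is a subgraph $F$ consisting of the rims, further edges of $B$, and one *stem* in each collar, a path from the rim to the outer boundary. Its only leaves are the outer ends of the stems. The number of its *branch vertices*, those of degree at least three, is at most four times the number of holes. A hole is *linked* if $F$ joins its rim to another rim.

A *stage* with $n=n_1+n_2+n_3$ steps consists of the following.

- **S1.** A graph $G^*$ obtained from $G$ by reductions and by deleting edges incident with a set $Z$ of $O((n+1)t^2)$ vertices.
- **S2.** A chart of $G^*$ of depth $s_0-14\lambda n$, with $1+n_1-n_3$ holes and Euler genus $n_2+2n_3$. The part of $\Gamma$ outside the collars meets more than $a$ columns of the grid model.
- **S3.** In the tour, $n_2$ further sites with disjoint crosses, and $n_3$ further pairs of sites whose inner boundaries are joined by disjoint paths that otherwise avoid the tour. All of this lies in $\Gamma$, outside the collars.
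- **S4.** A frame $F$ and disjoint crosses at some collars, whose union with $F$ has maximum degree at most $8$. All but at most $1+n_2+n_3$ holes are linked or have one of these crosses.

**Lemma 6.1.** There is no stage with $n_0$ steps.

*Proof.* By Lemma 4.1, $n_2<4t^2$ and $n_3<12t^2$. Likewise, fewer than $28t^2$ holes are linked or have a cross. So $n_1-n_3<28t^2+n_2+n_3$, and $n<28t^2+2n_2+3n_3<72t^2$. ∎

**Proposition 6.2 (Chuzhoy [Chu15]).** Every wall of size $\Theta(t(w+t))$ in a $K_t$-minor-free graph $G$ has a subwall of size $w$ that is flat in $G-Z$ for some set $Z$ of at most $t-5$ vertices. That is, the subwall lies on one side of a separation of $G-Z$ whose separator lies on its perimeter and contains its pegs, and this side is a flat society on the separator.

**Lemma 6.3.** There is a stage with $0$ steps.

*Proof.* We apply Proposition 6.2 with $w=10s_0$ to a suitably stretched wall. Its $O(ts_0)$ rows run in parallel and wind back and forth across the grid in $O(t)$ passes. Each pass contains $2s_0$ columns of the wall and crosses at least half of the columns of the grid. This needs only $O(t^5)$ rows of the grid.

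Delete the edges at $Z$ and reduce the flaps of the flat society. Number the concentric cycles of the flat subwall from its perimeter. Each is joined to the pegs by four disjoint paths, so they all survive and no flap meets two of them. Let $\Gamma$ be the disc bounded by cycle $2$. Cycles $2,\dots,s_0+1$ form the collar of its only hole. The wall supplies spokes and a stem.

The top sides of cycles $s_0+2$ and $s_0+3$ contain an entire pass. Each grid column that crosses this pass and avoids $Z$ contains a connected set meeting these two cycles and no earlier one. This set is not contained in a flap, so one of its vertices survives outside the collar. ∎

### 6.2 Extending the surface

Given a stage, let $J$ be the union of $B$ and the collars, and $W$ the set of branch vertices of $F$. With $c$ from Lemma 3.1 and $p$ from Lemma 5.2, put
$$d:=\lceil cps_0/\lambda\rceil=O(t^8\sqrt{\log t}).$$

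**Lemma 6.4.** Suppose $n<n_0$, and $J-W$ contains $d$ disjoint paths between the outer boundaries of two disjoint classes of collars, or a crooked transaction of order at least $d$ on one outer boundary. Then there is a stage with $n+1$ steps.

*Proof.* In each collar make the cycles other than the rim cozy. They avoid $W$. Lemma 3.1 with $k=\lambda$ gives a low linkage $\mathcal P$ of order at least $p$ that avoids $W$ and is crooked in the second case.

Make the $(\lambda+2)$th cycle of each cozy nest the rim, moving everything inside it to $B$. Let $s$ be the new depth. Apply Lemma 5.2, where $\Lambda$ is the union of $F$, the crosses from S4, $\mathcal P$, and the rims. Add $Z'$ to $Z$ and delete the edges between $Z'$ and $K$.

By (2) and (3), every path of $\mathcal P$ meeting $I$ or $I'$ has its middle part in $K$ and runs through both rectangles. By (4), the gap paths $P_1,\dots,P_w$ are exactly the paths meeting $I'$, and they do so in order.

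**The surface.** Attach a band to the two rim arcs of the strip, so that together with the rectangles it forms a disc bounded by $D_r$. Draw the flat rendition of $T$ in this disc. There are three possibilities.

- The band splits a hole in two. We increase $n_1$.
- The band adds a crosscap at one hole. We increase $n_2$.
- The band joins two holes into one. We increase $n_3$.

For $2\le j\le s-12\lambda$, combine $P_j$ and $P_{w+1-j}$ with the arcs at level $j$ that lead away from the gap. This gives one cycle around each new hole. These cycles are disjoint and parallel to the new boundary. This is clear if the gap paths are drawn straight along the band, and redrawing the inside of a disc does not affect it.

Let $X$ be the set of vertices on the middle parts of the side paths and on the rims outside $I\cup I'$. By (3), the rest of the graph attaches to $\Gamma\cup T$ only in $X$. So we may reduce in the whole graph all flaps of $T$ that avoid $X$.

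Every vertex of $X\cap T$ lies on a path within $X$ with both ends on $D_r$. Hence a flap meeting $X$ has two neighbours in $X$. For the same reason, a flap meeting a gap path or a new cycle has two neighbours on it. Thus the unreduced flaps avoid the gap paths and the new cycles.

Each component of $X$ touches the boundary. So at the new holes $X$ lies, together with these flaps, between the boundary and the new cycles with $j=2$. We make these cycles the new rims and move everything inside them to $B$. The new cycles define the new collars. We have lost at most $14\lambda$ cycles in total, and we forget surplus cycles to obtain the depth in S2.

**The tour.** Open the old collar containing $I$. Each new collar is inserted into the tour through $2\lambda$ spare columns. If there is only one, we use the spare columns on the side of $L_r$. It remains to provide S3.

Suppose two holes were joined, and consider the old collar containing $I'$. Its top $3\lambda$ levels stay in the tour as a site. The next $3\lambda$ levels form a second site, turned inside out. We insert it through a block of $2\lambda$ gap paths from the middle of the gap, which avoid the new collar. A piece of a column joins the two inner boundaries.

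Suppose a crosscap was added. Let $m=\lfloor w/2\rfloor$ and $\ell=s-8\lambda$. For $1\le|j|\le3\lambda$, join the first column of $P_{m-j}$ to the last column of $P_{m+j}$ along level $\ell+j$, passing the spare columns on the side of $R_r$. The arcs for $j$ and $-j$ form a cycle with these two gap paths, and the $3\lambda$ cycles are disjoint. The spare columns between levels $\ell+3\lambda$ and $\ell+1$ serve as spokes, and we insert this site. Add to it the parts of two of these columns between levels $\ell-1$ and $\ell-3\lambda$. The two columns, taken from level $\ell+3\lambda$ to level $\ell-3\lambda$, form a cross at the site.

**The frame.** Let $F^+$ be the union of $F$, the crosses at holes not touched by the band, $\mathcal P$, and the current rims. By (2) none of these lost an edge to $Z'$, and the reductions only shortened paths in them. The degrees in $W$ have not grown. Every other vertex has degree at most two in each of the four parts. So $F^+$ has maximum degree at most $8$.

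The new frame consists of the rims, a minimal subgraph of $F^+\cap B$ connecting the same rims, and stems. We take the stems from old stems or spare columns. After contracting the rims, the minimal subgraph is a forest whose leaves are rims. This gives the bound on branch vertices.

An untouched linked hole stays linked. Indeed, $F$ leads from its stem to the outer end of another old stem, and so has to reach another current rim. An untouched hole with a cross keeps it, subject to the last paragraph of this proof. The single new hole in the second and third possibility is allowed as a new exception.

Suppose a hole was split. Then $\mathcal P$ is crooked. If one of its paths joins the two sides of the gap, both new holes are linked. Otherwise each side has paths of $\mathcal P$ with both ends on that side. Two of them cross, since otherwise an innermost one has consecutive ends. So the new collars have disjoint crosses.

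Finally, if one of the old or new crosses meets another cross or the rim of another hole, then its hole is linked. We drop the crosses at linked holes and obtain S4. ∎

### 6.3 The proof of the Local Structure Theorem

*Proof of Theorem 1.2.* By Lemmas 6.1, 6.3, and 6.4 we reach a stage with $n<n_0$ where the hypothesis of Lemma 6.4 fails.

Choose $O(\log t)$ bipartitions of the holes that together separate every pair, and apply Menger's theorem to each. We obtain a set $Z_1\supseteq W$ of size $O(d\log t)$ such that no component of $J-Z_1$ meets two outer boundaries.

For each hole, the components meeting its outer boundary form a society with no crooked transaction of order at least $d$. Replace its collar by a disc carrying the rendition from Proposition 2.3, and reduce the flaps. In each bag of the vortex keep only its node and the vertices shared with other bags, at most $12d+1$ in all.

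Let $V_0$ consist of the embedded vertices, the kept vortex vertices, and the apices $Z\cup Z_1$. Outside the apices, the neighbourhood of each component of $G^*-V_0$ is an embedded clique on at most three vertices or lies in a trimmed bag.

Follow a component of $G-V_0$ through the earlier reductions. Either at some point it lies inside the reduced set and has at most three neighbours outside $Z$, or it ends up inside a component of $G^*-V_0$ and keeps its neighbours outside $Z$. Similarly, every path of $G-Z$ between vertices of $V_0$ survives in $G^*$. This gives the near embedding of the torso and the bound on the neighbourhoods, with $a=O(d\log t)$. Observation 2.1 gives the claim about minors.

Finally, let $C$ be a component of $G-V_0$. The grid columns avoiding $N(C)$ lie in one component of $G-N(C)$. By S2 one of them meets $V_0$, so this component is not $C$. ∎

## 7 Finding a grid

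We follow Chuzhoy and Tan [CT21], from whom we take crossbars, pseudo-grids, and slicing. Our saving comes from slicing recursively. Hajiaghayi's sixth-power bound [Haj26] rests on a local dichotomy that may overlap with Lemma 7.2; we do not use it.

Sets $A,B$ are *linked* if any $A'\subseteq A$ and $B'\subseteq B$ of equal size are joined by $|A'|$ disjoint paths. A *path-of-sets system* of length $\ell$ and width $w$ consists of disjoint connected graphs $C_1,\dots,C_\ell$, sets $A_i,B_i$ of size $w$ linked in $C_i$, and linkages from $B_i$ onto $A_{i+1}$. These linkages are internally disjoint from each other and from all $C_i$.

The next lemma adapts arguments of Leaf and Seymour [LS15] and Chekuri and Chuzhoy [CC16].

**Lemma 7.1.** For some constant $c$, a path-of-sets system of length $2t$ and width $ctk$ contains $K_{t,t}$ or the $(k\times k)$-grid as a minor.

*Proof.* Assume there is no such grid. We find in each $C_i$ a set of $t$ disjoint $A_i$–$B_i$ paths and a *hub*, a connected subgraph disjoint from them and adjacent to each. Joining these paths for odd $i$ through the even $C_i$ gives $K_{t,t}$.

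Take a linkage from $A_i$ onto $B_i$. Call two of its paths adjacent if a path internally disjoint from the linkage joins them. In this auxiliary graph take a spanning tree with the most leaves. If it has $t$ leaves, the other paths yield a hub.

Otherwise, consider a vertex $v$ such that all vertices within distance two of it in the tree have degree two. It has no non-tree edge $vu$: if the tree path to $u$ begins $v,v_1,v_2$, then exchanging $v_1v_2$ for $vu$ gains a leaf. Put $h=6k+3$. For large $c$, the auxiliary graph therefore has $t$ disjoint paths, each on $4h$ vertices of degree two.

Consider one of them. Link the $A_i$-ends of its middle $2h$ members to $B_i$-ends of members outside it. Half of these paths leave in the same direction. We obtain consecutive members $P_1,\dots,P_h$ and $h$ disjoint $P_1$–$P_h$ paths meeting all of them. These lie in the *region* formed by $P_1,\dots,P_h$ and the bridges of the linkage attached to $P_2,\dots,P_{h-1}$. Contract $P_1$ and $P_h$ to vertices $u$ and $v$.

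Suppose the region has no $u$–$v$ path disjoint from some path between the ends of $P_2$. By Proposition 2.2 it becomes planar after reducing flaps that avoid these four vertices. The unions of some $P_j$, $1<j<h$, with the interior of a crossing path form a bramble of order at least $h-2$. No flap contains a member of it, since the flap would have $u$, $v$, and two vertices of $P_2$ as neighbours.

Extend a tree-decomposition of the planar graph by one bag for each flap and its neighbours. Some bag meets all members of the bramble, and it is not a new bag. So the planar graph has treewidth at least $6k$ and contains the $(k\times k)$-grid as a minor [RST94]. This contradicts Observation 2.1.

So in each of the $t$ regions we can reroute $P_2$ and join $P_1$ to $P_h$ past it. These connections, together with the members not interior to a region, lie in one component after deleting the $t$ rerouted paths. This component is a hub. ∎

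A *ladder* is the union of two linkages, of directed *rails* and of *rungs*. It is *rigid* if every linkage from the starts onto the ends of the rails uses every rail edge that has an end on a rung but does not belong to that rung.

**Lemma 7.2.** There is $\varphi(N)=2^{O((\log N)^{2/3})}$ with the following property. Suppose a rigid ladder has $k_0$ rails and $N\ge\varphi(N)\ell k_0$ rungs, and each rung meets at least $\varphi(N)w$ rails, where $4$ divides $w$. Then it contains a path-of-sets system of length $\ell$ and width $w/4$.

*Proof.* Put $L=\log_2N$, $b=\lceil2^{L^{1/3}}\rceil$, and $\beta=2^{L^{2/3}}$. A non-empty set of rungs defines a *piece*: these rungs, with the minimal subpath of each rail containing its vertices on them. Every piece is a rigid ladder, since a rerouting within it extends along the rails.

**Slicing.** Consider a piece with $k$ rails and $n$ rungs. Take a maximal chain of separations of order $k$ between the starts and the ends of its rails, where separations are pairs of edge-disjoint subgraphs.

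Every rung meets one of the separators. Otherwise it lies in the part $M$ between two consecutive ones, and a rail leaves it by an edge $e$ of $M$. By rigidity, $k-1$ vertices separate the two separators in $M-e$. Adding $e$ to either side gives two separations of order $k$. By maximality they are the two consecutive ones, so $M$ has no vertex outside their separators, a contradiction.

Order the rungs by the first separator they meet. Take this separator for the rungs numbered $\lceil in/b\rceil$, $1\le i\le b$, and discard the at most $bk$ rungs meeting the chosen separators. The rest fall into $b$ *slices* of at most $n/b$ rungs each. Their pieces are disjoint and occur in the same order on every rail.

**Tight pieces.** A piece is *tight* if:

- (a) any $j$ of its rails meet at least $j$ of its rungs; and
- (b) after deleting fewer than $w$ rails and fewer than $w$ rungs, the remaining rungs lie in one component of the rail–rung incidence graph.

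We decompose each slice. If (a) fails, delete the offending rails and the rungs meeting them. If (b) fails, delete the offending rungs and split the rest into two non-empty families sharing fewer than $w$ rails.

Splitting does not increase the sum of $(\text{number of rails})-w$ over the families, and each family has at least $2w$ rails. So there are at most $k/w$ splits. We obtain tight pieces with at most $2k$ rails in total and lose at most $3k$ rungs.

At each split, let the family with fewer rungs give up *ownership* of the shared rails. Then each rail is owned by at most one piece per slice, and each piece owns all but at most $wL$ of its rails.

**The tree.** Start from the whole ladder. Whenever a piece has $n\ge8bk$, let its children be the tight pieces of its slices. They retain half of its rungs. The resulting tree has height $h\le L^{2/3}$, so its leaves have at least $N/(2^{h+3}b)$ rails in total.

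A child is *large* if it has at least $1/\beta$ times as many rails as its parent. A piece has at most $2b\beta$ large children. The *companions* of a leaf are itself, its ancestors, and the large children of its ancestors. There are $O(hb\beta)$ of them.

Call a rail $z$ *good* for a leaf if it is owned by the leaf and by all its non-root ancestors, and any two companions containing $z$ share at least $w$ rails. At most $hwL+O(hb\beta)^2w$ rails of a leaf are not good, which is at most half of them for suitable $\varphi$. So some rail $z$ is good for at least $N/(2^{h+4}bk_0)$ leaves. Keep only these leaves and their ancestors. The children of a piece now lie in distinct slices.

**The chain.** A *chain* is a sequence of kept pieces that are disjoint, occur in order along the rails, and in which consecutive pieces share $w$ rails. We claim that a piece of height $i$, with $k$ rails and $m$ leaves below it, has in its subtree a chain of length at least
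$$m\big/\big(8^i\,b^{\log k/\log\beta}\big).$$

A leaf is a chain by itself. If half of the $m$ leaves lie below children that are not large, one of these at most $b$ children has $m/(2b)$ leaves, and we use its chain.

Otherwise list the large children in order. If the first or the last has $m/8$ leaves, use its chain. If not, then among the others those of one parity have $m/8$ leaves. Replace each of these in the list by its chain. Any two consecutive members of the new list contain $z$ and are companions of a common kept leaf, so they share $w$ rails. This proves the claim. For suitable $\varphi$ we obtain a chain of $\ell$ tight pieces.

**Linking.** In a tight piece, orient each separation of order less than $w$ towards the rungs that avoid its separator. By (b) this is well defined. It is a tangle, because by (a) there are at least $3w$ rungs. Call a set of $j\le w$ vertices *free* if it lies on the small side of no separation of order less than $j$. The free sets form a matroid whose rank function is the least order of such a separation, capped at $w$ [RS91, (12.1)]. By Menger's theorem, any two free sets are linked.

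By (a), any $j\le w$ rails can be matched to distinct rungs, and fewer than $j/2$ vertices miss one matched pair. So any $j$ vertices on distinct rails include $j/2$ that form a free set. Of $w$ rails shared by consecutive pieces, we can thus choose $w/4$ whose last vertices in the first piece and whose first vertices in the second piece are both free. These rails complete the system. ∎

**Proposition 7.3 (Chuzhoy and Tan [CT21]).** There are constants $c,c'$ such that every graph of treewidth at least $\tau$, where $\tau/\log^{c'}\tau>c\kappa\ell^{48}$, contains a *hairy* path-of-sets system of length $\ell$ and width $\kappa$. This is a path-of-sets system with, for each $i$, a $\kappa$-set $X_i$ linked to $A_i$ in $C_i$, and a linkage from $X_i$ onto a set $Y_i$ in a further subgraph $S_i$. Any two disjoint subsets of $Y_i$ are linked in $S_i$. All these subgraphs and linkages are disjoint except at the stated ends.

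*Proof of Theorem 1.3.* Let $m$ be an even integer of order $t^2\log^5t$, with a large constant. Take a hairy system of length $\Theta(\log^2m)$ and width $\kappa$, to be chosen below. A *crossbar* in $C_i$ consists of $m$ disjoint $A_i$–$B_i$ paths and disjoint paths joining each of them to $X_i$ while avoiding the others.

Suppose every odd $C_i$ has a crossbar. Join their paths through the even $C_i$ into $m$ long paths. For each odd $i$ and any bisection of the long paths, $S_i$ realises a perfect matching across this bisection. By the cut-matching game [KRV09], $O(\log^2m)$ adaptively chosen bisections force the union of the matchings to have edge expansion $\Omega(1)$. Balanced separators of this minor have size $\Omega(m/\log^2m)$. But $K_t$-minor-free graphs on $m$ vertices have balanced separators of size $O(t\sqrt{m\log m})$ [PRS94], a contradiction.

So some $C_i$ has no crossbar. In it choose linkages $\mathcal P$ from $A_i$ onto $B_i$ and $\mathcal Q$ from $X_i$ onto $A_i$ whose union has the fewest edges. Contract the paths of $\mathcal P$ and apply Menger's theorem. Fewer than $m$ paths of $\mathcal P$ and fewer than $m$ further vertices separate the other paths of $\mathcal P$ from $X_i$. Declare these paths rails, and repeat with only the remaining paths of $\mathcal P$ contracted, for $D$ rounds in all.

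At least $\kappa-2mD$ paths of $\mathcal Q$ avoid the chosen vertices and do not end on a rail. Stop each just before it first meets a path of $\mathcal P$ that is not a rail, and call the results rungs. Each rung meets a rail from every round. The ladder is rigid, since a rail edge leaving a rung is not in $\mathcal Q$, and avoiding it would shrink $\mathcal P\cup\mathcal Q$.

Apply Lemma 7.2 with $\ell=2t$, $w=O(tk)$, $D=\lceil\varphi(N)w\rceil$, and $k_0\le mD$. This requires only $N$ and $\kappa$ of order $t^2mk\cdot(tk)^{o(1)}$. Lemma 7.1 then gives the grid. ∎

## 8 Shrinking the surface

The *representativity* of an embedded graph is the least number of vertices on a non-contractible closed curve that meets the graph only in vertices.

**Proposition 8.1 (Negami [Neg01]; Fuladi, Hubard, and de Mesmay [FHdM24]).** If $G_1,G_2$ are embedded in a surface of Euler genus $g\ge1$, then after applying a homeomorphism to $G_1$ they cross $O(g|E(G_1)||E(G_2)|)$ times.

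**Proposition 8.2 (Robertson and Seymour [RS86]).** Let a graph be drawn in a disc, with a non-crossing partition of some boundary vertices. Suppose every arc between boundary points that meets the graph only in vertices contains at least as many vertices as there are classes meeting both closed boundary arcs between its ends. Then the classes lie in disjoint trees.

*Proof of Theorem 1.4.* Let $\Gamma$ be the embedded graph and $\rho$ its representativity. By passing to a block, we may assume that all faces are discs bounded by cycles [MT01, Section 5.5]. In the vertex–face incidence graph, choose a subgraph $K$ with the fewest edges whose complement in $\Sigma$ is an open disc. It has cycle rank $g$ and consists of at most $3g$ *branches*, paths or cycles whose inner vertices have degree two. Cut $\Sigma$ open along $K$.

**Claim.** If two boundary nodes are joined in the disc by an incidence path with $\ell\le\rho/(6g)$ edges, then their distance along the boundary is at most $6g\ell$.

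*Proof.* We may assume that the path $P$ is internally disjoint from $K$. Then $K\cup P$ has two faces. The edges between them form an even subgraph $E$ made of at most $6g$ branches of $K\cup P$. Each has at most $\ell$ edges, or exchanging it for $P$ would shrink $K$.

So all cycles of $E$ are contractible, and only one face of $E$ contains non-contractible curves. An edge of $K$ with the same face on both sides yields such a curve, one that crosses $K$ exactly once. Hence one of the two faces is bounded by edges of $E$ alone. ∎

Take a spanning tree of the branches of minimum length. Each of the other $g$ branches is longest on a non-contractible cycle, so it has at least $2\rho/(3g)$ edges.

We may assume that $H$ has no isolated vertices. Contract the tree and apply Proposition 8.1. This embeds $H$ so that it crosses $K$ only in the $g$ long branches, $M=O(g^2|E(H)|)$ times in all. By pushing these branches across edges of $H$, we may assume that every edge is crossed at least twice.

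For each crossing choose a *gate*: a subpath of its branch with $50g$ edges and ends in $\Gamma$. As $\rho$ is a large multiple of $g^2M$, we can choose the gates in the right order, at distance at least $50g$ from each other and from the ends of the branches.

Each gate has two copies on the boundary of the disc. The halves of the faces along a copy are bounded by a connected subgraph of $\Gamma$, which we call a *terminal*. By the claim, the terminals are disjoint and meet the boundary only within distance $6g$ of their gates. In particular, terminals of different gates do not contain copies of the same vertex. Delete all other boundary vertices and contract each terminal to a boundary vertex.

The pieces of $H$ in the disc are stars and arcs, and they give a non-crossing partition of the $2M$ terminals. To check Proposition 8.2, take an arc with $x<2M$ vertices. Cut it at the terminals and at the boundary nodes of $K$. A part with $y$ other vertices yields an incidence path with at most $2y+4$ edges, whose ends lie outside the gates or in gates of terminals on the arc. Replace it by a boundary path with at most $6g(2y+4)$ edges, which passes at most $y$ further gates. The resulting walk covers one of the two boundary arcs and meets at most $x$ terminals, as required.

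So the pieces are realised by disjoint trees. Glue the disc back together. For each vertex of $H$, take as its branch set the tree of its star together with both terminals of each incident gate. The remaining trees and terminals provide the edges of $H$. ∎

**Corollary 8.3.** Suppose a graph is $(a,b,d)$-near embedded in a surface of Euler genus $g$, and its embedded part excludes the $1$-subdivision of the non-planar $t$-vertex graph $H$ as a minor. Then it can be obtained by clique-sums from graphs that are $(a',b+4g,d)$-near embeddable in surfaces where $H$ does not embed, where $a'=a+O(g^5t^2+gd(b+g))$.

*Proof.* If $H$ embeds in the surface, Theorem 1.4 gives a non-contractible curve through $O(g^4t^2)$ vertices. Choose it simple and crossing each vortex disc at most once. This is possible because a curve crossing a disc twice splits into two curves with fewer crossings, one of them non-contractible.

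Make the vertices on the curve apices. Where it cuts off the points $p_i,\dots,p_j$ of a vortex, do the same with the bags $X_i$ and $X_j$. The vortex then falls into disjoint parts.

Cut along the curve and cap the one or two holes. Merge the vortex parts along each cap into one vortex by concatenating their path decompositions. If the surface falls apart, the graph is a clique-sum over the apices.

Each cut lowers the total genus or splits it into two positive parts, so there are at most $2g$ cuts. Each adds at most two vortices. ∎

## 9 From local to global

A set $X$ is *well-linked* if every separation $(A,B)$ has order at least $\min\{|A\cap X|,|B\cap X|\}$. Balanced separators show that the treewidth is then at least $|X|/3-1$. We need a grid that agrees with $X$, and we obtain it with only a constant-factor loss.

**Lemma 9.1.** Let $X$ be well-linked in $G$, and let $G'$ be an edge-minimal spanning subgraph in which it is still well-linked. Take any model of the $(5a\times5a)$-grid in $G'$, where $a\ge2$. If $K\subseteq V(G)$ has at most $a$ neighbours and contains no column, then $|K\cap X|\le a$.

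*Proof.* Otherwise at most $a$ vertices of $X$ lie outside $K$. So $G'$ has a separation $(A,B)$ of order at most $2a$ with $X\subseteq A$ and a column in $B\setminus A$. Choose it of minimum order $o$, and then with $B$ minimal.

Let $uv$ be an edge of that column. By minimality, $G'-uv$ has a separation $(C,D)$ of order $\mu-1$, where $\mu=\min\{|C\cap X|,|D\cap X|\}$, $u\in C\setminus D$, and $v\in D\setminus C$.

The separation $(A\cap C,B\cup D)$ of $G'$ has order at least $\mu$. Hence $|(C\cap D)\setminus A|<o$. So some column avoids $A\cap B$, $(C\cap D)\setminus A$, $u$, and $v$. It lies in $B\setminus A$ and, by symmetry, in $D\setminus C$.

By submodularity, $(A\cup C\cup\{v\},B\cap D)$ has order at most $o+\mu-\mu=o$. Since $u\in B\setminus D$, this contradicts the choice of $(A,B)$. ∎

*Proof of Theorem 1.1.* Let $a$ be as in Theorem 1.2. By Theorem 1.3 there is $\theta=t^{12+o(1)}$, with $\theta\ge2a$, such that a $K_t$-minor-free graph with a well-linked set of size $\theta$ has a $(5a\times5a)$-grid minor.

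We use the standard induction. We show that for every $H$-minor-free $G$ and every set $X$ of at most $\theta$ vertices, the graph obtained by making $X$ a clique has the required form. If $|V(G)|\le\theta$, all vertices can be apices. Otherwise enlarge $X$ to size $\theta$.

Suppose a separation $(A,B)$ shows that $X$ is not well-linked. Apply induction to $G[A]$ with the set $(X\cap A)\cup(A\cap B)$, which has fewer than $\theta$ vertices, and likewise to $G[B]$. Attach both to a clique on $X\cup(A\cap B)$, all of whose vertices are apices.

Suppose $X$ is well-linked. Take a grid model as in Lemma 9.1, and let $V_0$ be given by Theorem 1.2. For each component $K$ of $G-V_0$, the set $X_K=N(K)\cup(K\cap X)$ has at most $2a$ vertices. The graph $G[K\cup N(K)]$ misses a column, so induction applies to it with $X_K$.

Attach the results to the graph obtained from $G[V_0\cup X]$ by making $X$ and all $X_K$ cliques. After deleting $X$, this graph is a subgraph of the torso at $V_0$. So it is $(\theta+a,O(t^2),O(t^8\sqrt{\log t}))$-near embeddable in Euler genus $O(t^2)$. The $1$-subdivision of $H$ is triangle-free, so the embedded part excludes it. Corollary 8.3 finishes the proof, at the cost of $O(t^{12}\sqrt{\log t})$ further apices. ∎

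## 10 Conclusion

We have not determined the optimal bound. The statement one would most like to have is the following.

**Problem 10.1.** Does the GMST hold with all parameters in $t^{2+o(1)}$?

Our exponent is $12=3+3+2+4$. The collars have $t^3$ cycles, flattening a strip loses a factor $t^3$, orthogonalising loses $t^2$, and finding the grid loses $t^4$. Corollary 8.3 separately costs $t^{12}$, so any further progress must also improve the step that shrinks the surface.
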